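# Compact Hyperkähler Manifolds: Ricci-Flat Potentials and Walls

Claude

*Autonomous unpublished manuscript*

Every Kähler class $\alpha$ on a compact hyperkähler manifold $X$ contains a unique Ricci-flat form $\omega_\alpha$. Yau's theorem proves that this form exists but does not say what it is. Huybrechts showed in [H1] that the lattice $(H^2(X,\mathbb Z),q)$ governs much of the complex geometry of $X$, and pointed out the lack of explicit metrics. We show that the lattice, together with some wall-crossing numbers, also gives exact information about the metric. This holds in every dimension and throughout the moduli space.

Write $\omega_\alpha=\omega^0_\alpha+2i\partial\bar\partial\Phi_\alpha$, where the reference form $\omega^0_\alpha$ is linear in $\alpha$ and $\Phi_\alpha$ has mean zero. The Hessian of $\alpha\mapsto\Phi_\alpha$ does not depend on the reference forms, and it determines the Ricci-flat potential up to a linear function of $\alpha$. We study its values
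$$\varphi=\partial_\eta^2\Phi_\alpha\in C^\infty(X),\qquad \eta\in H^{1,1}(X)_{\mathbb R},\quad q(\alpha)=1,\quad q(\alpha,\eta)=0,\quad q(\eta)=-1 .$$
For an integral class $\delta$, let $m$ be the length of its projection to the positive three-space of the metric, and put $u=\max\{q(\delta,\eta)-m,0\}$. We assume $b_2(X)\ge7$, as in all known examples. The first result is Theorem 6.1.

* All mixed Monge–Ampère energies of $\varphi$, including its Dirichlet energy, are given by explicit convergent series in $u$ and $m$. The series run over the classes $\delta$ which define walls of Kähler cones. Their coefficients are intersection numbers.

For instance, for every Ricci-flat metric on a fourfold of $K3^{[2]}$ type,
$$30\pi\int|\nabla\varphi|^2d\mu=\sum_{\substack{q(\delta)=-2\\ \operatorname{div}\delta=1}}\Big(\frac{10u^4}{m}-4u^5\Big)+\sum_{\substack{q(\delta)=-2\\ \operatorname{div}\delta=2}}\Big(\frac{5u^4}{m}-2u^5\Big)+\sum_{\substack{q(\delta)=-10\\ \operatorname{div}\delta=2}}\frac{u^5}{16},$$
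where $\mu$ is the normalized volume. The intersection numbers come from the non-separated families of [H1]. Each wall gives two families which agree over a punctured disc, and one compares the top self-intersections of a class on the two total spaces.

The other two results are pointwise (Theorems 7.1 and 7.2). They hold for the dense set of anisotropic data defined in 1.3.

* At every point of $X$, the function $\varphi$ is bounded above by an explicit series. On a K3 surface the bound is $\varphi\le\frac1{12\pi}\sum_{\delta^2=-2}u^3$.
* At an isolated fixed point of an automorphism acting trivially on $H^2$, the value of $\varphi$ equals an explicit series. Such points exist on every manifold of generalized Kummer type.

Earlier descriptions of Ricci-flat K3 metrics are expansions near degenerate limits, as in [GW] and the physical proposal [KTZ]. The closest work is that of Lin, Shao, Wang and Yin [LSWY]. They used supersymmetry and string duality to derive automorphic expressions for integrated four-point functions of the K3 sigma model. The two-dimensional case of Theorem 6.1 is a geometric counterpart of their result, and the idea of computing such a quantity from a differential equation on moduli space is found there. Pioline [P] used the same strategy for the Kawazumi–Zhang invariant, and series of the above shape go back to Zagier [Z]. The connection and the fibre integrals used below are related to constructions of Donaldson [D] and Schumacher [S]. I know of no precedent for the formulae in higher dimensions or for the pointwise statements.

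We do not obtain the metric tensor at a general point. Nor do we address the classification of deformation types asked for in [H1], on which there has been much recent progress [EM, FWZ]. The proofs use no model of $X$ and no Lagrangian fibration.

The plan is as follows. Sect. 1 collects what is needed about the moduli space of metrics. Sect. 2 constructs a two-form on this space and defines the wall-crossing numbers as its periods; Sect. 3 computes them in examples. In Sect. 4 the two-form is restricted to hyperbolic three-spaces, where it yields a system of Laplace equations. Sect. 5 determines the singularities of the solutions. The main results follow in Sect. 6 and 7.

## 1. Preliminaries

**1.1** — Let $X$ be an irreducible symplectic manifold of dimension $2n$ with $b_2\ge7$. Let $q$ be the Beauville–Bogomolov form on $\Lambda=H^2(X,\mathbb Z)$, and define $c_X$ by $\int\alpha^{2n}=c_Xq(\alpha)^n$.

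A hyperkähler structure consists of a metric $\langle\,,\rangle$ and complex structures $I_1,I_2,I_3=I_1I_2$, with Kähler forms $\omega_i=\langle I_i\cdot,\cdot\rangle$. We always scale so that $q(\omega_i)=1$, and put $d\mu=\omega_1^{2n}/c_X$. The classes of the $\omega_i$ span an oriented positive three-space $P\subset\Lambda_{\mathbb R}$. We identify classes with their harmonic representatives. Those in $P^\perp$ have type $(1,1)$ for every $I_i$. Recall that $b_1=0$ and that there are no non-zero Killing fields.

We write $d^c_if=\iota_{\nabla f}\omega_i$, so that $dd^c_if=2\sqrt{-1}\,\partial\bar\partial f$ for $I_i$. The Laplacian of the metric is $\Delta_X=\operatorname{tr}\operatorname{Hess}$. The finite group $\operatorname{Aut}_0$ of automorphisms acting trivially on $\Lambda$ preserves the hyperkähler structure and deforms with it [HT2, Thm. 2.1].

**1.2** — Fix a connected component of the Teichmüller space of hyperkähler metrics. Let $\Gamma\subset O(\Lambda)$ be its monodromy group and $\mathcal M=-\mathcal M\subset\Lambda$ its set of primitive MBM classes, which we call *wall classes*. They have negative square. Let $\mathrm{Gr}$ be the contractible manifold of positive three-spaces, with their given orientation. The *wall* of $\delta$ is $D_\delta=\{P\mid P\perp\delta\}$. It is connected and has codimension three. We use three known results.

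* The period map identifies the component with $\mathrm{Gr}^\circ=\mathrm{Gr}\setminus\bigcup_{\delta\in\mathcal M}D_\delta$ [AV1].
* The group $\Gamma$ has finite index in $O(\Lambda)$ [V].
* There are finitely many $\Gamma$-orbits in $\mathcal M$ [AV2].

In particular, $q$ is bounded on $\mathcal M$, the walls are locally finite, and $\mathrm{Gr}^\circ$ is open and simply connected. By the Local Torelli Theorem and Yau's theorem, the marked hyperkähler manifolds form smooth families locally on $\mathrm{Gr}^\circ$. These families are locally unique up to $\operatorname{Aut}_0$.

**1.3** — A *pair* $(P,\eta)$ consists of $P\in\mathrm{Gr}^\circ$ and $\eta\in P^\perp$ with $q(\eta)=-1$. Put $W=P\oplus\mathbb R\eta$. The positive three-spaces in $W$ form a hyperbolic three-space $\mathbb H_W\subset\mathrm{Gr}$, which we identify with the sheet of $\{q=-1\}\subset W$ containing $\eta$. Let $\Delta$ be its Laplacian.

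A frame $\omega_i$ of $P$ gives an oriented orthonormal frame $e_i$ of $\mathbb H_W$, where $e_i$ moves $\omega_i$ towards $\eta$ and fixes the other two classes. Write a fixed class $\alpha\in W$ as $\alpha=\sum x_i\omega_i+a\eta$. Then $a$ is a function and $x=\sum x_ie_i$ a vector field on $\mathbb H_W$, with
$$\operatorname{grad}a=-x,\qquad \operatorname{div}x=-3a,\qquad |x|^2-a^2=q(\alpha).\tag{1}$$

The pair is *anisotropic* if $W$ is defined over $\mathbb Q$ and contains no non-zero rational isotropic vector. The stabilizer $\Gamma_W\subset\Gamma$ of $W$ and of the sheet then acts cocompactly on $\mathbb H_W$, by Godement's criterion.

Anisotropic pairs are dense. Indeed, a quadratic space of dimension at least seven over $\mathbb Q_p$ contains every quaternary one, in particular the anisotropic one. Anisotropy is an open condition, and Grassmannians satisfy weak approximation.

**1.4** — For a pair $(P,\eta)$ and $\delta\in\mathcal M$, let $m=m_\delta>0$ be the length of the projection of $\delta$ to $P$. Put
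$$u=u_\delta=\max\{q(\delta,\eta)-m,\,0\},\qquad \rho=\rho_\delta=q(\delta,\eta)^2-m^2 .$$
The projection of $\delta$ to $W$ has square $-\rho$. Hence $D_\delta$ meets $\mathbb H_W$ if and only if $\rho>0$, and then exactly one of $\pm\delta$ has $u>0$. The intersection is transverse and consists of one point. For this choice of sign, the distance $r$ from that point to $P$ satisfies
$$\sinh r=m/\sqrt\rho,\qquad e^{-r}=u/\sqrt\rho .\tag{2}$$
At the point itself, $q(\alpha,\delta)=\sqrt\rho\,a$ for $\alpha\in W$.

**1.5** — View the harmonic form $\eta$ as a skew endomorphism commuting with the $I_i$. Then $N=-\eta^2$ is quaternionic Hermitian and non-negative. Put $\Theta=N-1$. Let $\sigma_k(\Theta)$ be the $k$-th elementary symmetric function of its $n$ quaternionic eigenvalues. Let $T_{k-1}(\Theta)$ act on each eigenline by $\sigma_{k-1}$ of the remaining eigenvalues.

For $\alpha=\sum x_i\omega_i+a\eta$ and $q=q(\alpha)$, the endomorphism $|x|^2-a^2N=q-a^2\Theta$ has quaternionic determinant and adjugate
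$$\mathrm{Pf}=\sum_{k=0}^n(-1)^ka^{2k}q^{n-k}\sigma_k(\Theta),\qquad C=\sum_{k=1}^n(-1)^{k-1}a^{2k-2}q^{n-k}T_{k-1}(\Theta).$$
Diagonalizing $\eta$ gives, for tangent vectors $\xi,\zeta$,
$$\alpha^{2n}=\mathrm{Pf}\cdot\omega_1^{2n},\qquad 2n\,\alpha^{2n-1}\wedge\xi^\flat\wedge\zeta^\flat=\Big\langle C\Big(\sum x_iI_i-a\eta\Big)\xi,\zeta\Big\rangle\,\omega_1^{2n}.\tag{3}$$
Since $\alpha^{2n-1}$ is closed, the skew tensor $C(\sum x_iI_i-a\eta)$ is divergence free. So is its part which is even in $a$. As the $I_i$ are parallel, every $T_{k-1}(\Theta)$ is divergence free.

**1.6** — Fix $I_1,\omega_2,\omega_3$, and let $\omega(t)$ be the Ricci-flat form in the class $\cosh t\,[\omega_1]+\sinh t\,[\eta]$. This path lies over the geodesic in the direction $e_1$. Its volume form is constant. So $\omega'(t)$ is closed, primitive and of type $(1,1)$, hence harmonic. Write
$$\omega''(0)=\omega_1+dd^c_1\varphi,\qquad\int\varphi\,d\mu=0 .\tag{4}$$
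By homogeneity, this is the function $\varphi$ of the introduction.

With $H=\operatorname{Hess}\varphi$, the metric at time $t$ is $\langle G\cdot,\cdot\rangle$, where
$$G=1-t\,\eta I_1+\tfrac{t^2}2\,(1+H+I_1HI_1^{-1})+O(t^3).$$
The second complex structure at time $t$ is $G^{-1}I_2$, so $I_2GI_2^{-1}=G^{-1}$. The terms of order two give
$$H+\sum_iI_iHI_i^{-1}=2\Theta,\qquad\text{and hence}\qquad \Delta_X\varphi=2\sigma_1(\Theta).\tag{5}$$
In particular, the same function $\varphi$ appears in (4) for all three directions $e_i$.

**Definition 1.7** — The *Monge–Ampère energies* of the pair $(P,\eta)$ are
$$J_k=\int\varphi\,\sigma_k(\Theta)\,d\mu,\qquad 1\le k\le n .$$

By (5), $k\,\sigma_k(\Theta)=\frac12\operatorname{tr}_{\mathbb R}(T_{k-1}(\Theta)H)$. Integration by parts yields
$$\int\langle T_{k-1}(\Theta)\nabla\varphi,\nabla\varphi\rangle\,d\mu=-2kJ_k .\tag{6}$$
In particular, the Dirichlet energy is $\mathcal E:=\int|\nabla\varphi|^2d\mu=-2J_1$. We set $J_{n+1}=0$.

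## 2. Wall-Crossing Numbers

Let $\pi:\mathcal Y\to B$ be one of the local families over $\mathrm{Gr}^\circ$. Call a lift of a tangent vector of $B$ *horizontal* if the Lie derivatives of $\omega_1,\omega_2,\omega_3$ along it are harmonic on the fibre.

**Lemma 2.1** — *Horizontal lifts exist, are unique, and preserve $d\mu$.*

*Proof.* Two horizontal lifts differ by a vertical field $V$ for which each $L_V\omega_i$ is both exact and harmonic. Thus $V$ is a Killing field, and $V=0$. The paths of 1.6, with their product structure, provide horizontal lifts which preserve the volume form. Their directions span the tangent space $\operatorname{Hom}(P,P^\perp)$. $\square$

For $\alpha\in\Lambda_{\mathbb R}$, let $\alpha^h$ be the fibrewise harmonic representative, extended by zero on horizontal vectors. We complete it to a two-form
$$\tilde\alpha=\alpha^h+\beta+\gamma$$
on $\mathcal Y$, where $\beta$ has one horizontal argument and $\gamma$ has two.

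Take horizontal lifts $\xi,\xi'$ of commuting vector fields on $B$, and let $d_X$ be the differential along the fibres. The form $d\tilde\alpha$ vanishes on all triples containing a vertical vector if and only if
$$d_X\beta(\xi)=L_\xi\alpha^h,\qquad d_X\gamma(\xi,\xi')=\iota_{[\xi,\xi']}\alpha^h-L_\xi\beta(\xi')+L_{\xi'}\beta(\xi).\tag{7}$$
The first right hand side is exact, since the class $\alpha$ is constant. Let $\beta(\xi)$ be its unique coclosed primitive. The second right hand side is then closed, because $d^2=0$, and hence exact. Let $\gamma(\xi,\xi')$ be its primitive of mean zero.

The form $d\tilde\alpha$ is now closed and horizontal. Therefore $d\tilde\alpha=\pi^*\tau(\alpha)$ for a three-form $\tau(\alpha)$ which is linear in $\alpha$. Define
$$\kappa(\alpha)=\pi_*\big(\tilde\alpha^{2n+1}\big),\qquad\text{so that}\qquad d\kappa(\alpha)=(2n+1)\,c_X\,q(\alpha)^n\,\tau(\alpha).\tag{8}$$
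The construction is canonical. So $\kappa$ is a $\Gamma$-equivariant two-form on all of $\mathrm{Gr}^\circ$, with values in polynomials of degree $2n+1$ in $\alpha$. It is closed modulo the subspace
$$\mathcal L=\{q^n\cdot\ell\mid\ell\text{ linear}\}.$$

Orient the normal directions to $D_\delta$ by the coordinates $q(\delta,\omega_i)$. Let $R_\delta$ be the integral of $\kappa$, modulo $\mathcal L$, over a small linking sphere at a point of $D_\delta$ which lies on no other wall. The other walls have codimension at least three in $D_\delta$, so the choice of the point does not matter.

The stabilizer of $\delta$ in $\Gamma$ fixes $R_\delta$. By the Borel density theorem, so does the identity component of $O(\delta^\perp)$. Hence
$$R_\delta(\alpha)\equiv\sum_{k=1}^nN_{\delta,k}\;q(\alpha,\delta)^{2k+1}q(\alpha)^{n-k}\pmod{\mathcal L}.\tag{9}$$

**Definition 2.2** — The numbers $N_{\delta,k}$ are the *wall-crossing numbers* of $\delta$.

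They depend only on the $\Gamma$-orbit of $\pm\delta$. So there are only finitely many of them.

**2.3** — These numbers do not depend on the metrics. Near a point $P_0\in D_\delta$ as above, parametrize the positive three-spaces in $P_0\oplus\mathbb R\delta$ by $(z,t)$. Here $z$ is a holomorphic coordinate for the period $\omega_2+i\omega_3$ which vanishes on $\delta^\perp$, and $t=q(\delta,\omega_1)$. As linking sphere take the boundary of a small cylinder $\{|z|\le\varepsilon,\ |t|\le\varepsilon\}$.

Over the top and the bottom, the complex structures $I_1$ form holomorphic families $\mathcal X^+$ and $\mathcal X^-$ over a disc. For $z\neq0$ the complex structure does not depend on $t$. So the two families agree over the punctured disc, and their central fibres are non-separated in the sense of [H1]. If the identification has monodromy in $\operatorname{Aut}_0$, make a finite base change and divide the result by its degree.

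The family over the sphere is obtained by gluing $\mathcal X^+$ to $\mathcal X^-$ with reversed orientation. On its total space, $\tilde\alpha$ is a closed extension of $\alpha$. Any other linear choice of extensions changes the top self-intersection by an element of $\mathcal L$. Let $\mathcal Z$ resolve the bimeromorphic map $\mathcal X^+\dashrightarrow\mathcal X^-$, and let $\alpha^\pm$ be the pull-backs of $\alpha$. Their difference is supported on exceptional divisors, and
$$R_\delta(\alpha)\equiv\int_{\mathcal Z}\Big((\alpha^+)^{2n+1}-(\alpha^-)^{2n+1}\Big).\tag{10}$$

**2.4** — Suppose that $x_0$ is an isolated fixed point of an element of $\operatorname{Aut}_0$. It extends to a local section $s$, which is horizontal by Lemma 2.1. Its $\operatorname{Aut}_0$-orbit extends over the simply connected space $\mathrm{Gr}^\circ$, and is preserved by a subgroup of finite index in $\Gamma$. When dealing with $x_0$ we replace $\Gamma$ by this subgroup.

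The form $\tilde\alpha-\pi^*s^*\tilde\alpha$ is closed. Hence so is
$$\kappa^\sharp=\pi_*(\tilde\alpha-\pi^*s^*\tilde\alpha)^{2n+1}=\kappa-(2n+1)\,c_X\,q^n\,s^*\tilde\alpha .$$
Its period around $D_\delta$ is the top self-intersection of the extension of $\alpha$ which has degree zero on the section. This polynomial has the form (9), with one more term $N_{\delta,0}\,q(\alpha,\delta)\,q(\alpha)^n$. This defines $N_{\delta,0}=N_{\delta,0}(x_0)$.

## 3. Examples

Suppose that $\mathcal X^+\dashrightarrow\mathcal X^-$ is a standard flop with exceptional divisor $Q\subset\mathcal Z$. Let $\ell\subset\mathcal X^+$ be a flopped line and put $d=\alpha\cdot\ell$. Then $\alpha^-=\alpha^++d\,Q$, and (10) becomes
$$R_\delta\equiv-d\int_Q\sum_{i=0}^{2n}(\alpha^+)^i(\alpha^-)^{2n-i}.\tag{11}$$

**3.1. Projective spaces.** For the elementary transformation in one $\mathbb P^n$, the two families are related by such a flop with $Q=\mathbb P^n\times\mathbb P^n$ [H2]. If $h,h'$ are the two hyperplane classes, then $\alpha^+|_Q=d\,h$ and $\alpha^-|_Q=-d\,h'$. Thus
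$$R_\delta\equiv(-1)^{n+1}d^{2n+1}.$$
For a K3 surface, $\mathcal M$ is the set of $(-2)$-classes, $c_X=1$ and $N_{\delta,1}=1$.

**3.2. Fourfolds of $K3^{[2]}$ type.** Here $c_X=3$, and there are three kinds of wall classes [HT1, Mo].

A class of square $-10$ and divisibility two corresponds to a plane, with $\ell=\delta/2$. This case is covered by 3.1.

A class of square $-2$ corresponds, at a general point of its wall, to a divisor $E$ which is a $\mathbb P^1$-bundle over a K3 surface $Z$; see [GK]. One has $E=\delta$ in divisibility one and $E=2\delta$ in divisibility two. Put $\zeta=-\frac12E|_E$ and $\bar\alpha=\alpha+\frac d2E$. On $Q=E\times_ZE$ we have $\alpha^+=\bar\alpha+d\,\zeta$ and $\alpha^-=\bar\alpha-d\,\zeta'$. So (11) gives
$$R_\delta\equiv10\,d^3\int_Z\bar\alpha^2+2\,d^5\int_E\zeta^3 .$$
The Fujiki relation gives $\int_Z\bar\alpha^2=-\frac12q(E)q(\bar\alpha)$ and $\int_E\zeta^3=-\frac38q(E)^2$. Moreover, $q(\bar\alpha)=q(\alpha)-\frac14d^2q(E)$. Hence
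$$R_\delta\equiv-5\,q(E)\,d^3q(\alpha)+\tfrac12\,q(E)^2d^5 .$$
Altogether:

| $(q(\delta),\operatorname{div}\delta)$ | $N_{\delta,1}$ | $N_{\delta,2}$ |
|---|---|---|
| $(-2,1)$ | $10$ | $2$ |
| $(-2,2)$ | $5$ | $1$ |
| $(-10,2)$ | $0$ | $-1/32$ |

**3.3. Isolated fixed points.** Consider the generalized Kummer variety of dimension $2n$, and translate by a point of order $n+1$. The fixed subschemes are the orbits with sum zero, and there are finitely many of them. So 2.4 applies to every manifold of this deformation type. It also applies to O'Grady's sixfolds [MW].

## 4. The Laplace Equations

We now restrict to $\mathbb H_W\cap\mathrm{Gr}^\circ$ and to classes $\alpha=\sum x_i\omega_i+a\eta\in W$. The functions $\varphi$ on the fibres form one function on the total space. Its gradient and Laplacian in the directions of $\mathbb H_W$, computed with horizontal lifts, are written $\operatorname{grad}\varphi$ and $\Delta\varphi$. The symbol $\nabla$ always refers to the fibre. We identify two-forms on $\mathbb H_W$ with vector fields by the Hodge star.

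**Proposition 4.1** — *One has*
$$\beta(e_i)=a\,d^c_i\varphi,\qquad\gamma=-\varphi\,x-a\operatorname{grad}\varphi .$$
*Moreover, at every point of the total space,*
$$\Delta\varphi=3\varphi+3|\nabla\varphi|^2-3\mathcal E .\tag{12}$$

*Proof.* Along the geodesic in the direction $e_i$, the derivative of $\omega_i$ is $\eta$ and the other two Kähler forms are constant. By (4), the derivative of $\eta$ is $\omega_i+dd^c_i\varphi$. Since the class $\alpha$ is constant, $L_{e_i}\alpha^h=a\,dd^c_i\varphi$. The form $d^c_i\varphi$ is coclosed, which proves the formula for $\beta$.

Use normal coordinates at a point of $\mathbb H_W$. Let $F_{23}$ be the commutator of the lifts of the second and third coordinate fields, and put $V=F_{23}-I_1\nabla\varphi$. If $a=0$ at the given point, then (7) and (1) give
$$d_X\gamma_{23}=\iota_{F_{23}}\alpha^h+x_2\,d^c_3\varphi-x_3\,d^c_2\varphi=\iota_V\alpha^h-x_1\,d_X\varphi .$$
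Here we used that $I_1\nabla\varphi$ contracts with $\omega_1,\omega_2,\omega_3$ to $-d_X\varphi$, $-d^c_3\varphi$, $d^c_2\varphi$, respectively. Taking $\alpha=\omega_1,\omega_2,\omega_3$ shows that $V$ preserves all three forms. Hence $V=0$.

Thus $F_{23}=I_1\nabla\varphi$, and $\gamma_{23}=-x_1\varphi$ when $a=0$. The same holds after cyclic permutation. By linearity in $\alpha$,
$$\gamma=-\varphi\,x+a\chi$$
for some $\chi$ which has fibrewise mean zero and does not depend on $\alpha$.

Now evaluate $d\tilde\alpha=\pi^*\tau$ on the three horizontal lifts:
$$\tau=\operatorname{div}\gamma+\sum_{\rm cyclic}\beta(e_1)(F_{23})=-\langle x,\operatorname{grad}\varphi+\chi\rangle+a\,\big(3\varphi+\operatorname{div}\chi+3|\nabla\varphi|^2\big).$$
Horizontal lifts preserve $d\mu$. So integration over the fibre gives $\tau=3a\mathcal E$. Comparing the coefficients of $x$ yields $\chi=-\operatorname{grad}\varphi$. Comparing those of $a$ yields (12). $\square$

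**Proposition 4.2** — *On $\mathbb H_W\cap\mathrm{Gr}^\circ$,*
$$\kappa=-(2n+1)\,c_X\sum_{k=1}^n(-1)^kq^{n-k}\Big((2k+1)\,a^{2k}J_k\,x+a^{2k+1}\operatorname{grad}J_k\Big),\tag{13}$$
*and for $1\le k\le n$,*
$$\Delta J_k=(2k+1)(2k+3)\,J_k-(2k+2)(2k+3)\,J_{k+1}.\tag{14}$$

*Proof.* Expanding $\tilde\alpha^{2n+1}$ gives
$$\frac{\kappa(e_2,e_3)}{2n+1}=\int(\alpha^h)^{2n}\gamma_{23}-2n\int(\alpha^h)^{2n-1}\wedge\beta(e_2)\wedge\beta(e_3).$$
The operator $C$ is symmetric and commutes with the $I_i$. Hence $\langle CI_iI_2\nabla\varphi,I_3\nabla\varphi\rangle$ equals $\langle C\nabla\varphi,\nabla\varphi\rangle$ for $i=1$ and vanishes for $i=2,3$. By (3) and Proposition 4.1,
$$\frac{\kappa(e_2,e_3)}{(2n+1)c_X}=-x_1\int\big(\varphi\,\mathrm{Pf}+a^2\langle C\nabla\varphi,\nabla\varphi\rangle\big)\,d\mu+a\int\big(\chi_1\mathrm{Pf}+a^2\langle C\eta I_2\nabla\varphi,I_3\nabla\varphi\rangle\big)\,d\mu .$$
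By (6), the first integral equals $\sum_{k\ge1}(-1)^k(2k+1)a^{2k}q^{n-k}J_k$. The second is a linear combination of the $a^{2k}q^{n-k}$ with $k\ge1$, since $\chi$ has mean zero. So (13) holds with some vector fields $Z_k$, independent of $\alpha$, in place of $\operatorname{grad}J_k$.

By (1), the divergence of $(2k+1)a^{2k}J_kx+a^{2k+1}Z_k$ is
$$(2k+1)\,a^{2k}\langle x,\operatorname{grad}J_k-Z_k\rangle+a^{2k+1}\big(\operatorname{div}Z_k-(2k+1)(2k+3)J_k\big)-2k(2k+1)\,q\,a^{2k-1}J_k .$$
By (8), the divergence of $\kappa$ lies in $\mathcal L$. The polynomials $a^{2k}x_iq^{n-k}$ and $a^{2k+1}q^{n-k}$ with $k\ge1$ are linearly independent modulo $\mathcal L$. The coefficients of the former give $Z_k=\operatorname{grad}J_k$. The coefficients of the latter give (14). $\square$

To diagonalize (14), put
$$w_{jk}=4^{j-k}\,\frac{(2j+2)\,(2k+1)!}{(k-j)!\,(k+j+2)!}\qquad(0\le j\le k).$$
Then $w_{jj}=1$, and for $k>j$
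$$\big((2k+2)^2-(2j+2)^2\big)\,w_{jk}=2k(2k+1)\,w_{j,k-1}.$$
This immediately gives the following.

**Corollary 4.3** — *For $1\le j\le n$, the function $F_j=\sum_{k=j}^nw_{jk}J_k$ satisfies*
$$\Delta F_j=(2j+1)(2j+3)\,F_j .$$
*The function $F_0=\sum_{k=1}^nw_{0k}J_k$ satisfies $\Delta F_0=3F_0-3\mathcal E$.* $\square$

## 5. Behaviour at the Walls

Let $p\in\mathbb H_W$ be a point lying on a wall, and let $r$ be the distance to $p$. The function
$$G_j(r)=\frac{e^{-(2j+2)r}}{\sinh r}$$
satisfies $\Delta G_j=(2j+1)(2j+3)G_j$ for $r>0$, and $G_j=1/r+O(1)$. The metrics degenerate as $r\to0$. We will not need to know how they do so, because positivity controls the energies.

**Lemma 5.1** — *Let $A\ge0$ be a smooth function on a punctured ball around $p$ with $|\Delta A|\le c\,A$ for a constant $c$. Suppose that $\Delta F=(2j+1)(2j+3)F$ and $|F|\le c\,A$ there. Then $F$ is the sum of a multiple of $G_j$ and a function which is smooth at $p$.*

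*Proof.* Let $M(r)$ be $\sinh r$ times the mean of $A$ over the sphere of radius $r$. Then $M''-M$ is $\sinh r$ times the mean of $\Delta A$, so $|M''|\le(c+1)M$. By Gronwall's inequality, $M$ stays bounded as $r\to0$.

The spherical mean of $|F|$ is therefore $O(1/r)$. Thus $F$ is integrable, and $(\Delta-(2j+1)(2j+3))F$ is a distribution supported at $p$. A derivative of the Dirac mass would produce a singularity of order at least $r^{-2}$, which the bound excludes. $\square$

Put
$$c_0=\frac1{4\pi(2n+1)\,c_X}.$$

**Proposition 5.2** — *Near $p$ one has $J_k=b_k/r+O(1)$, where*
$$b_k=(-1)^kc_0\sum_\delta N_{\delta,k}\,\rho_\delta^{\,k+1/2}.$$
*The sum runs over the wall classes with $p\in D_\delta$ and $q(\delta,\eta)>0$.*

*Proof.* Since $N\ge0$, each of the integrals
$$A_k=\int\langle T_{k-1}(N)\nabla\varphi,\nabla\varphi\rangle\,d\mu$$
is non-negative. The tensors $T_{k-1}(N)$ and $T_{k-1}(\Theta)$ are related by a constant unitriangular matrix. By (6), the $A_k$ and the $J_k$ are thus related by a constant invertible matrix.

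Put $A=\sum A_k$. Then $|J_k|\le cA$ for all $k$, and (14) gives $|\Delta A|\le cA$. Lemma 5.1 therefore applies to $F_1,\dots,F_n$. It follows that there are constants $b_k$ with
$$J_k=b_k/r+O(1),\qquad \operatorname{grad}J_k=b_k\operatorname{grad}(1/r)+O(1).$$

By (13), the integral of $\kappa$ over the sphere of radius $r$ tends, as $r\to0$, to
$$c_0^{-1}\sum_{k=1}^n(-1)^kb_k\,a(p)^{2k+1}q^{n-k}.\tag{15}$$

On the other hand, perturb the small ball around $p$ so that it meets the walls one at a time. This shows that its boundary is homologous in $\mathrm{Gr}^\circ$ to the sum of the linking spheres of the walls through $p$. The orientations agree, since the derivative of $q(\delta,\omega_i)$ in the direction $e_i$ is $q(\delta,\eta)>0$. Hence (15) is congruent to $\sum_\delta R_\delta$ modulo $\mathcal L$. Substitute $q(\alpha,\delta)=\sqrt{\rho_\delta}\,a(p)$ in (9) and compare coefficients. $\square$

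For the pointwise results we need one more estimate.

**Lemma 5.3** — *The function $\max_X\varphi$ is bounded near $p$.*

*Proof.* Move along a path of unit speed in $\mathbb H_W\cap\mathrm{Gr}^\circ$, and trivialize the family by horizontal lifts. By 1.6, the derivative of the metric has operator norm at most $\sqrt{\sigma_1(N)}$. By (5), $\int\sigma_1(N)\,d\mu=n$.

Let $\bar d=\iint\operatorname{dist}\,d\mu\,d\mu$ be the mean distance. The segment inequality for non-negative Ricci curvature [CC, Thm. 2.11] bounds the derivative of $\bar d$ by $c(n)\operatorname{diam}$. By the Bishop–Gromov inequality, $\operatorname{diam}\le c(n)\,\bar d$. So $\log\bar d$ is uniformly Lipschitz along such paths, and the diameter is bounded near $p$.

The Green function of the metric, normalized with respect to $d\mu$, is bounded below by $-c(n)\operatorname{diam}^2$ [BM, Thm. 3.2]. Since $\Delta_X\varphi\ge-2n$ and $\varphi$ has mean zero, we obtain $0\le\max\varphi\le c(n)\operatorname{diam}^2$. $\square$

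## 6. The Energies

For $0\le j\le n$ define
$$S_j=c_0\sum_{\delta\in\mathcal M}\Big(\sum_{k=\max\{j,1\}}^n(-1)^k\,w_{jk}\,N_{\delta,k}\,\rho_\delta^{\,k-j}\Big)\frac{u_\delta^{2j+2}}{m_\delta}.$$
By (2), each class with $u_\delta>0$ satisfies
$$\rho^{k-j}\,u^{2j+2}/m=\rho^{k+1/2}\,G_j(r),\tag{16}$$
where $r$ is the distance to the point $D_\delta\cap\mathbb H_W$.

Suppose that the pair is anisotropic. The points of $\mathbb H_W$ on walls then form finitely many $\Gamma_W$-orbits, and the number of them within distance $r$ is $O(e^{2r})$. Since $G_j=O(e^{-3r})$, all the series $S_j$ converge absolutely. They define $\Gamma_W$-invariant functions with $\Delta S_j=(2j+1)(2j+3)S_j$ away from the walls.

**Theorem 6.1** — *Let $X$ be an irreducible symplectic manifold of dimension $2n$ with $b_2\ge7$. For every hyperkähler metric on $X$, every $\eta\in P^\perp$ with $q(\eta)=-1$, and every $1\le j\le n$, the series $S_j$ converges absolutely and*
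$$\sum_{k=j}^nw_{jk}\int\varphi\,\sigma_k(\Theta)\,d\mu=S_j .$$
*These equations form a unitriangular system, so they determine all the energies $J_1,\dots,J_n$.*

*Proof.* First let the pair be anisotropic. By Lemma 5.1, Proposition 5.2 and (16), the functions $F_j$ and $S_j$ have the same singularity at every point of $\mathbb H_W$ which lies on a wall. Their difference is therefore a smooth $\Gamma_W$-invariant solution of
$$\Delta f=(2j+1)(2j+3)f .$$
Since $\Gamma_W$ is cocompact and the coefficient is positive, the maximum principle gives $f=0$.

The left hand side of the formula is continuous in $(P,\eta)$, and anisotropic pairs are dense. It remains to show that $S_j$ converges locally uniformly on the space of all pairs.

Choose $B$ with $-q(\delta)\le B$ on $\mathcal M$. Suppose $u_\delta>0$, and let $\delta'$ be the component of $\delta$ in the negative definite space $W^\perp$. Then $\rho_\delta-q(\delta')=-q(\delta)$. Hence
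$$0<\rho_\delta\le B,\qquad -q(\delta')\le B,\qquad u_\delta\le B/2m_\delta .$$
So $\delta$ lies within a bounded distance of the isotropic cone of $W$, which has dimension three. For $T\ge1$, the number of such lattice points with $T\le m_\delta\le2T$ is $O(T^3)$. Each contributes $O(T^{-2j-3})$, which is $O(T^{-5})$. Summing over dyadic $T$ proves convergence.

These bounds are locally uniform in $(P,\eta)$, and every term of the series is continuous. $\square$

**Corollary 6.2** — *For $n=1$,*
$$\int|\nabla\varphi|^2d\mu=\frac1{6\pi}\sum_{\delta^2=-2}\frac{u_\delta^4}{m_\delta}.$$
*For $n=2$,*
$$\int|\nabla\varphi|^2d\mu=\frac1{10\pi c_X}\sum_{\delta\in\mathcal M}\Big(N_{\delta,1}\frac{u_\delta^4}{m_\delta}-2N_{\delta,2}\,u_\delta^5\Big).$$

*Proof.* Use $\mathcal E=-2J_1$. For $n=1$ apply 3.1. For $n=2$ one has $w_{12}=1$, so $J_1=S_1-S_2$, and $\rho-u^2=2um$ whenever $u>0$. $\square$

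Together with the table in 3.2, this gives the formula stated in the introduction.

## 7. Pointwise Results

For an anisotropic pair put
$$v=\sum_{k=1}^nw_{0k}J_k-S_0 .$$
By Theorem 6.1, this is an explicit series over the wall classes. By Corollary 4.3,
$$\Delta v=3v-3\mathcal E .\tag{17}$$
The poles of the two terms of $v$ cancel, by Proposition 5.2 and (16). So $v$ is bounded on $\mathbb H_W\cap\mathrm{Gr}^\circ$.

Here are the first two cases. For $n=1$ one has $w_{01}=\frac12$, and for K3 surfaces
$$v=\frac1{12\pi}\sum_{\delta^2=-2}u_\delta^3 .$$
For $n=2$ one has in addition $w_{02}=\frac5{16}$, and
$$v=\frac1{20\pi c_X}\sum_{\delta\in\mathcal M}\Big(N_{\delta,1}\,u_\delta^3-\tfrac14N_{\delta,2}\,u_\delta^4\,(u_\delta+5m_\delta)\Big).$$

**Theorem 7.1** — *For every anisotropic pair, $\varphi\le v$ at every point of $X$.*

*Proof.* Let $G>0$ be the sum of the functions $G_0$ centred at the points of $\mathbb H_W$ which lie on walls. If there are no such points, take $G=0$. Then $G$ is $\Gamma_W$-invariant and $\Delta G=3G$.

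Fix $\varepsilon>0$. By Lemma 5.3, the invariant function $\max_X\varphi-v-\varepsilon G$ tends to $-\infty$ at the walls. By cocompactness it attains its maximum. So $\varphi-v-\varepsilon G$ attains its maximum at some point of the total space.

At that point, the second derivatives along the horizontal lifts of the three geodesics are non-positive. Equations (12) and (17) give
$$0\ge\Delta(\varphi-v-\varepsilon G)=3(\varphi-v-\varepsilon G)+3|\nabla\varphi|^2 .$$
Hence the maximum is non-positive. Now let $\varepsilon\to0$. $\square$

**Theorem 7.2** — *Let $x_0$ be an isolated fixed point of an element of $\operatorname{Aut}_0$. Then for every anisotropic pair*
$$\varphi(x_0)=v-c_0\sum_{\delta\in\mathcal M}N_{\delta,0}(x_0)\,\frac{u_\delta^2}{m_\delta}.$$

*Proof.* The function $\varphi$ is invariant under $\operatorname{Aut}_0$. Hence $\nabla\varphi(x_0)$ is fixed by an automorphism which has no non-zero fixed vector at $x_0$, so it vanishes. The section $s$ through $x_0$ is horizontal. By (12) and (17), the function $\psi=v-\varphi(x_0)$ therefore satisfies $\Delta\psi=3\psi$.

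By Theorem 7.1, $\psi\ge0$. Apply Lemma 5.1 with $A=F=\psi$ near a point $p$ on a wall. It gives $\psi=b_0G_0+(\text{smooth})$ for some constant $b_0$.

By Proposition 4.1,
$$s^*\tilde\alpha=-\varphi(x_0)\,x-a\operatorname{grad}\varphi(x_0).$$
The function $v$ and its gradient are bounded near $p$. Indeed, $v$ is a linear combination of smooth functions and of the $G_j$, with total residue zero. So the integral of $s^*\tilde\alpha$ over the sphere of radius $r$ around $p$ tends to $-4\pi b_0\,a(p)$.

Combining this with (15), the period of the closed form $\kappa^\sharp$ around $p$ is
$$c_0^{-1}\sum_{k=0}^n(-1)^kb_k\,a(p)^{2k+1}q^{n-k}.$$
As in Proposition 5.2, this is the sum of the periods around the walls through $p$. The terms with $k=0$ give
$$b_0=c_0\sum_\delta N_{\delta,0}\,\sqrt{\rho_\delta}.$$

By (16), the function $\psi$ and the series $c_0\sum N_{\delta,0}u_\delta^2/m_\delta$ thus have the same singularities. Both are $\Gamma_W$-invariant and satisfy $\Delta f=3f$. By the maximum principle they coincide. $\square$

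For a fixed metric, $\varphi(x_0)$ is a quadratic form in $\eta$, and it depends continuously on the metric. By density, Theorem 7.2 determines it for all pairs. It therefore determines the value $\Phi_\alpha(x_0)$ of the Ricci-flat potential on the whole Kähler cone, up to the linear function which reflects the choice of reference forms.

## 8. Further Remarks

The constant in Corollary 6.2 can be compared with the Eguchi–Hanson metric. Suppose that a $(-2)$-curve of class $\delta$ has small area $m=\pi r_0^2$, and that $\eta$ is concentrated near it. On the Eguchi–Hanson space, equation (5) gives $\varphi=-1/(2\pi^2r^2)$ for $r\ge r_0$, whose Dirichlet energy is $2/(3\pi m)$. This agrees with the term $u^4/(6\pi m)$ at $u=\sqrt2$. The comparison is not used in the proofs.

Theorem 6.1 can also be read as a restriction on the wall classes. For fixed $P$, each $J_k$ is a polynomial in $\eta$. Each term of $S_j$, however, is supported on a spherical cap in the unit sphere of $P^\perp$. The wall classes of any hyperkähler manifold with $b_2\ge7$, weighted by their wall-crossing numbers, must therefore be so arranged that these terms add up to a polynomial.

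The assumption $b_2\ge7$ serves to provide enough compact quotients of hyperbolic three-space. The differential equations of Sect. 4 hold whenever $b_2\ge4$. Finally, (12) holds at every point of $X$, and it becomes linear exactly where $\nabla\varphi$ vanishes. Solving it at a general point would determine the dependence of the Ricci-flat metric on its Kähler class. This remains open.
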